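\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\Hc}{\mathcal H}
\newcommand{\tG}{\widetilde G}
\newcommand{\Gs}{G_{\rm sc}}
\newcommand{\id}{{\rm id}}
\newcommand{\reg}{{\rm reg}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large \bf Anomalies of compact Lie groups on lattices of finite-dimensional spins}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study which 't Hooft anomalies $\omega\in H^{d+3}(BG,\Z)$ of a compact Lie
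group $G$ are carried by an exact, strictly local action on a $d$-dimensional
lattice with finite-dimensional sites. We prove that every anomaly occurs for
$d=2$, and that every anomaly of finite order occurs for $d=1$, for $d=3$ if $G$
is connected, and for all $d$ if the identity component of $G$ is a torus.
Together with a known obstruction, this settles the question in dimensions one
and two. In particular, we realize the anomalous $SO(5)$ symmetry of the
deconfined quantum critical point by finite-depth circuits on five qubits per site.
\end{abstract}

\section{Introduction}

A bosonic quantum system in $d$ space dimensions with a compact Lie group $G$ of
unitary symmetries may have an 't Hooft anomaly. The anomalies of group cohomology
type are the classes in $H^{d+3}(BG,\Z)$. In \cite{cglw} (see also \cite{en}),
Chen, Gu, Liu and Wen attached to each such class an action of $G$ on a lattice
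with the Hilbert space $L^2(G)$ at each site. For finite $G$ this is a system of
ordinary spins, but for $\dim G>0$ the sites are infinite-dimensional. Which
anomalies of a continuous group can be carried by an exact symmetry of a lattice
with {\em finite-dimensional} sites? This question is in the tradition of the
Nielsen--Ninomiya theorem \cite{nn}.

The general results on it have been negative. In \cite{ks}, Kapustin and Sopenko
proved that a connected compact Lie group acting on a spin chain has no anomaly.
In \cite{liu}, Liu proved that the anomaly of any compact Lie group acting on a
spin chain has finite order. Building on the work of Tu, Long and Else
\cite{tle}, he argued that in every dimension the lattice anomalies should be the
torsion classes. His argument bounds the anomalies that can occur and does not
construct any. Recent exact realizations of anomalous connected groups, such as
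\cite{tpf} and \cite{cop}, use infinite-dimensional sites. Ando and Ohmori
(\cite{ao}, Section VI) record the existence of finite-dimensional realizations of
anomalous continuous symmetries as open, and their impossibility as an informal
conjecture. Particular examples are known for disconnected groups, from the pivot
Hamiltonians of \cite{ttvv}.

In this paper we prove the following (Theorem \ref{tmain}). {\em Let
$\omega\in H^{d+3}(BG,\Z)$ have finite order. Suppose that $d\le 2$, or that $d=3$
and $G$ is connected, or that the identity component of $G$ is a torus. Then
$\omega$ is the anomaly of a continuous, translation invariant action of $G$ by
circuits of bounded depth on a lattice with finite-dimensional sites.}
For connected $G$ the dimension of a site need involve only the primes dividing the
order of $\omega$.

Since $H^5(BG,\Z)$ is finite, in two dimensions {\em every} anomaly of {\em every}
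compact Lie group is realized. In one dimension the realizable classes are
exactly the torsion classes. The informal conjecture therefore fails for global
anomalies in dimensions two and three, already for connected groups. In three
dimensions we prove existence only. We do not prove the expected statement that
classes of infinite order cannot occur there.

Several anomaly indices for lattice actions are now in use (\cite{en}, \cite{ks},
\cite{kx}, \cite{kaw}, \cite{cgt}, \cite{jy}). We identify our anomalies in a way
that does not depend on a choice among them. For every closed subgroup
$H\subset G$ we show that, after on-site regular representations of $H$ are
adjoined, our action becomes conjugate to the model of \cite{cglw} for $\omega|_H$.

The mechanism is symmetry fractionalization. To illustrate it, take the vertex and
plaquette operators $A_v$, $B_p$ of the toric code, add a qubit $\vec\sigma_v$ at
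each vertex, and put
$$\vec S=\sum_v \tfrac14(1-A_v)\vec\sigma_v,\qquad Q=\sum_p\tfrac14(1-B_p).$$
As $\prod_vA_v=\prod_pB_p=1$ on a torus, these generate an action of
$SO(3)\times U(1)$. The electric particle has spin $\frac12$ and the magnetic
particle has charge $\frac12$. (For the $U(1)$ symmetry generated by the toric
code itself, see \cite{gpvst}.) In general we show that $\omega$ is pulled back from
a finite $2$-group attached to a finite cover $\tG\to G$. We then couple the
corresponding lattice model to a finite-dimensional representation of $\tG$ on
which the kernel of the cover acts freely. This freeness lets us solve the Gauss
law site by site, so that the Hilbert space is a tensor product.

Several of these ingredients are known. That fractionalization turns anomalies of
finite higher symmetries into anomalies of $G$ is explained in \cite{bbcw} and
\cite{bch}. Lattice models for finite $2$-groups appear in \cite{kt}, \cite{bp} and
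\cite{fc}, and finite extensions of $G$ were used to build gapped boundaries in
\cite{www}. Regular representations were used as ancillas to disentangle
symmetries in \cite{ss}.

Section 2 defines what it means to realize an anomaly and proves a gauge fixing
lemma. Section 3 shows that the torsion classes in question come from finite
covers. Section 4 constructs the actions and identifies their anomalies.

\section{Lattice actions and their anomalies}

In this section we fix our setting, recall the standard anomalous actions, and
prove two lemmas for later use.

Throughout, $d\ge1$ and $e(t)=\exp(2\pi it)$. Simplicial chains are unnormalized
and integral, and cochains take values in $\R/\Z$. For a set $H$, we write $EH$ for the
contractible simplicial set whose set of $n$-simplices is $H^{n+1}$. The identity
component of a Lie group $G$ is $G^0$. We shall use the fact that a compact Lie
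group has a finite subgroup meeting all its components \cite{lee}.

A {\em spin system} has a copy of a Hilbert space $\mathcal S$ at each site of
$\Z^d$. It is {\em finite} if $\dim\mathcal S<\infty$. A {\em local operator} is a
bounded operator on finitely many sites. A {\em quantum cellular automaton} (QCA) is
a $*$-isomorphism of algebras of local operators which, like its inverse, enlarges
supports by at most a fixed distance, its {\em range}. Distances are taken in the
maximum norm.

A {\em layer} is conjugation by a product of commuting unitaries, one for each
site, each supported within a fixed distance of its site. A {\em circuit} is a
finite composition of layers. This agrees with the usual notion, since a layer
splits into finitely many layers of disjoint gates. A QCA conjugates circuits to
circuits.

An {\em action} of a compact Lie group $G$ on a finite spin system is a
homomorphism $g\mapsto\alpha_g$ to the translation invariant QCAs, of uniformly
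bounded range, such that $\alpha_g(O)$ is continuous in $g$ for each local
operator $O$.

We triangulate $\R^d$ in the standard way. A simplex is a coordinatewise increasing
sequence of points of $\Z^d$ whose last and first terms differ by a vector in
$\{0,1\}^d$. Each vertex is the initial point of $2^d-1$ edges, and degrees of
freedom on an edge are assigned to its initial point. Let $M$ be the quotient by
$L\Z^d$ for large $L$. We regard $M$ as a simplicial set, with vertex set $\Lambda$ and
fundamental cycle $[M]=\sum_\sigma\epsilon(\sigma)\sigma$.

We shall compute with unitaries on $M$. Their effect on local operators will always
be given by translation invariant formulas of bounded range that do not depend on
$L$. They therefore define QCAs on $\Z^d$, and identities valid on $M$ hold for
these QCAs.

A {\em field} with values in a simplicial set is a simplicial map $z$ from $M$ to
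it. A {\em local function} of $z$ is one of the form $\Phi(z)=\langle\eta,z_*[M]\rangle$
with $\eta$ a Borel $d$-cochain. Multiplication by $e(\Phi)$ is then a circuit. The notation
$|z\rangle\mapsto e(c(z))|gz\rangle$ stands for the operator $\Psi\mapsto\Psi'$ on
$L^2$-functions of fields given by $\Psi'(gz)=e(c(z))\Psi(z)$.

Let $H$ be a compact Lie group. By a theorem of Wigner \cite{wig}, the Borel
cohomology group $H^{d+2}(H,\R/\Z)$ is naturally isomorphic to $H^{d+3}(BH,\Z)$. For
finite $H$ the isomorphism is the Bockstein map $\beta$. Let $\theta$ be an
$H$-invariant Borel $(d+2)$-cocycle on $EH$. The {\em standard action}
(\cite{cglw}, \cite{en}) on the spin system with sites $L^2(H)$ is
$$S_\theta(g)|x\rangle=e(s_\theta(g,x))|gx\rangle,\qquad
s_\theta(g,x)=\sum_\sigma\epsilon(\sigma)\,
\theta(g^{-1},1,x_{\sigma_0},\dots,x_{\sigma_d}),$$
where $x\in H^\Lambda$. For $\theta=0$ it is the on-site regular action, which we
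denote by $\reg$.

\begin{lem}\label{lstandard}
Let $\mu$ be a Borel cochain on $EH$, not necessarily invariant, with
$\delta\mu=\theta$. There is a local function $\Phi$ such that
\begin{equation}\label{estandard}
\langle g^*\mu-\mu,w\rangle=s_\theta(g,x)+\Phi(gx)-\Phi(x)
\end{equation}
for all $g\in H$, all fields $x$, and all chains $w$ with $\partial w=x_*[M]$.
\end{lem}

\begin{proof}
Put $\mu^0=\theta(1,\cdot)$. The cocycle identity for $\theta$ gives
$\delta\mu^0=\theta$ and
$$g^*\mu^0-\mu^0=\theta(g^{-1},\cdot)-\theta(1,\cdot)
=\delta\big(\theta(g^{-1},1,\cdot)\big).$$
The cocycle $\mu-\mu^0$ equals $\delta\eta$, where $\eta=(\mu-\mu^0)(1,\cdot)$. Now take
$\Phi(x)=\langle\eta,x_*[M]\rangle$.
\end{proof}

It follows from (\ref{estandard}) that $S_\theta$ is a representation. Adding an
invariant cochain to $\mu$ does not change the left side of (\ref{estandard}), so
cohomologous cocycles give actions that are conjugate by a circuit.

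\begin{de}\label{drealize}
An action $\alpha$ of $G$ on a finite spin system {\em realizes}
$\omega\in H^{d+3}(BG,\Z)$ if for each closed subgroup $H\subset G$ there are a
cocycle $\theta$ representing $\omega|_H$ and a QCA $\Theta$ such that
$$\alpha_g\otimes\reg_g=\Theta\,(\id\otimes S_\theta(g))\,\Theta^{-1}
\quad\mbox{ for }g\in H.$$
\end{de}

For finite $H$, every spin system in this definition is finite. The following
well-known lemma shows that the finite subgroups already determine $\omega$.

\begin{lem}\label{ldetect}
Let $H$ be a compact Lie group. A class in $H^r(BH,\Z)$ that vanishes on all finite
subgroups is zero.
\end{lem}

\begin{proof}
By the transfer of \cite{bg}, restriction to the normalizer of a maximal torus is
injective. So we may assume that $H^0$ is a torus. Let $F_k$ be generated by a
fixed finite subgroup meeting all components and by the elements of $H^0$ of order
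dividing $k!$. Then $F_k$ is finite, and $F_\infty=\bigcup_kF_k$ is an extension of
$\pi_0H$ by the torsion subgroup of $H^0$. The inclusion of this torsion subgroup in
$H^0$ induces an isomorphism on the $\Z/m$-cohomology of classifying spaces. Hence so
does the inclusion $F_\infty\subset H$, and
$$H^r(BH,\Z/m)=\varprojlim H^r(BF_k,\Z/m).$$
Our class is thus divisible by every $m$. As $H^r(BH,\Z)$ is finitely generated, the
class is zero.
\end{proof}

\begin{rem}\label{rindex}
Consider any anomaly index with values in $H^{d+3}(BG,\Z)$ that commutes with
restriction to subgroups, is unchanged by finite on-site ancillas and by
conjugation, and takes the value $[\theta]$ on the standard actions of finite groups.
By Lemma \ref{ldetect}, it takes the value $\omega$ on every action that realizes $\omega$.
\end{rem}

We now turn to gauge fixing. Let $A$ be a finite group and let $\N=A^\Lambda$. For
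$\lambda\in A$, write $\lambda_v$ for the element of $\N$ equal to $\lambda$ at $v$
and to $1$ elsewhere. Let $R$ be a unitary representation of $\N$ on the Hilbert
space $\Hc$ of a spin system on $M$, with each $R(\lambda_v)$ supported within distance
$1$ of $v$. Call an operator {\em invariant} if it commutes with $R(\N)$.

A {\em slice} is a family of projections $P_v$ $(v\in\Lambda)$ with two properties.
First, $R(\lambda_u)$ commutes with $P_v$ for $u\ne v$. Second, the projections
$$P_v^\lambda=R(\lambda_v)P_vR(\lambda_v)^{-1}\qquad(\lambda\in A)$$
act on the site $v$ alone and are mutually orthogonal with sum $1$. Put
$P_I=\prod_{v\in I}P_v$ and $P=P_\Lambda$. Then $P\Hc$ is again a tensor product over the sites.

\begin{lem}\label{lslice}
The map $J=|\N|^{1/2}P$ is unitary from the space $\Hc^{\N}$ of invariant vectors onto
$P\Hc$. Moreover:

(a) If $O$ is invariant and supported on $I$, then $JOJ^{-1}$ is supported within
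distance $1$ of $I$.

(b) Every operator on $P\Hc$ supported on $I$ equals $JOJ^{-1}$ for an invariant
$O$ supported within distance $2$ of $I$.
\end{lem}

\begin{proof}
For $\lambda\in\N$ we have $R(\lambda)PR(\lambda)^{-1}=\prod_vP_v^{\lambda(v)}$. These
projections are orthogonal with sum $1$. So $J$ is unitary, and
$J^{-1}\Psi=|\N|^{-1/2}\sum_\lambda R(\lambda)\Psi$.

In (a) we obtain $JOJ^{-1}=\sum_\lambda POR(\lambda)P$. If $\lambda(v)\ne1$ for some
$v\notin I$, then
$P_vOR(\lambda)P_v=OP_vP_v^{\lambda(v)}R(\lambda)=0$. Hence
\begin{equation}\label{ecompress}
JOJ^{-1}=\sum_{\lambda\in A^I}POR(\lambda)P,
\end{equation}
which proves (a).

For (b), regard the given operator as an operator $O_0=P_IO_0P_I$ on $\Hc$
supported on $I$. Let $I'$ be the $1$-neighbourhood of $I$, and put
\begin{equation}\label{elift}
O=\sum_{\lambda\in A^{I'}}R(\lambda)\,P_{I'}O_0\,R(\lambda)^{-1}.
\end{equation}
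By construction $O$ commutes with $R(\lambda_v)$ for $v\in I'$. For $v\notin I'$, the operator
$R(\lambda_v)$ commutes with every factor in (\ref{elift}). So $O$ is invariant.
As $PR(\lambda)P_{I'}=0$ for $1\ne\lambda\in A^{I'}$, we have $PO=O_0P$, that is, $JO=O_0J$.
\end{proof}

We shall use two consequences. If $U$ is a circuit normalizing $R(\N)$, then
$JUJ^{-1}$ is a QCA. If $J'$ comes from a second slice, then $J'J^{-1}$ is a QCA. In each
case one applies (b) and then (a). The formulas (\ref{ecompress}) and
(\ref{elift}) do not depend on the size of $M$.

\section{Finite covers and torsion classes}

In this section we attach to each finite cover of $G$ a simplicial set $X$, which
models a finite $2$-group, together with a map $BG\to|X|$. We prove that under our hypotheses
every torsion class is pulled back along such a map.

A {\em finite cover} is a surjective homomorphism $p:\tG\to G$ of compact Lie groups
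with finite kernel $A$. We do not assume that $A$ is abelian. Put $K=\pi_0\tG$ and let $f:\tG\to K$ be the
projection. Being connected, $\tG^0$ centralizes $A$.

For a nonempty set $B$, let $Y(B)$ be the simplicial set whose $n$-simplices are
all families
$$\big((b_i)_{0\le i\le n},\ (a_{ij})_{0\le i<j\le n}\big),\qquad b_i\in B,\ a_{ij}\in A.$$
The simplicial operators act on the indices, with the convention $a_{ii}=1$. Fix an
element of $B$ and insert it as a new first vertex, with the label $1$ on all new edges.
This is an extra degeneracy, so $Y(B)$ is contractible. A field with values in $Y(B)$ is an
arbitrary labelling of the vertices of $M$ by $B$ and of its edges by $A$.

Let $\T$ be the simplicial group with
$$\T_n=\{(\gamma_0,\dots,\gamma_n)\in\tG^{n+1}\mid p(\gamma_0)=\cdots=p(\gamma_n)\}.$$
If $\tG$ acts on $B$, then $\T$ acts on $Y(B)$ by
\begin{equation}\label{eact}
\gamma\cdot(b_i,a_{ij})=(\gamma_ib_i,\ \gamma_ia_{ij}\gamma_j^{-1}).
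\end{equation}
Put $Y=Y(K)$ and $X=Y/\T$. Both have finitely many simplices in each degree. If $\gamma$
fixes a simplex of $Y$, then all $\gamma_i$ lie in $\tG^0$ and so commute with $A$.
By (\ref{eact}) they are then equal. Thus the stabilizer of every simplex is the
diagonal subgroup $\tG^0$.

\begin{lem}\label{lfib}
There is a homotopy fibration
$$B\tG^0\longrightarrow BG\stackrel{\kappa}{\longrightarrow}|X|,$$
natural in the cover, whose monodromy is induced by conjugation in $\tG$. We have
$\pi_1X=\pi_0G$, $\pi_2X\cong A\cap\tG^0$, and $\pi_iX=0$ for $i>2$. For $i>0$, the
$i$th cohomology of $X$ with coefficients in a local system of finitely generated
abelian groups is finite.
\end{lem}

\begin{proof}
Regard $\T$ and $\widetilde Y=Y(\tG)$ as simplicial spaces, and put $\Gamma=\T/\tG^0$. The group $\T$
acts freely on $\widetilde Y$, the group $\Gamma$ acts freely on $Y$, and both spaces are
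contractible. So $|\widetilde Y/\T|$ and $|X|$ are classifying spaces of $|\T|$ and
$|\Gamma|$. The map between them induced by $f$ is the projection of the fibration
attached to the extension $\tG^0\to|\T|\to|\Gamma|$.

The homomorphism $|\T|\to G$ is a bundle with contractible fibre $|EA|$. Hence the map
\begin{equation}\label{eequiv}
|\widetilde Y/\T|\longrightarrow|EG/G|=BG
\end{equation}
induced by $p$ is a weak equivalence. This defines $\kappa$. The homotopy groups of $X$ follow from the long
exact sequence. They are finite, so a finite covering space of $|X|$ is rationally acyclic.
As $X$ has finite skeleta, the last assertion follows.
\end{proof}

In particular, $\beta:H^{d+2}(X,\R/\Z)\to H^{d+3}(X,\Z)$ is an isomorphism. A cocycle on
$X$ is the same as a $\T$-invariant cocycle on $Y$. For such a cocycle $\xi$ of
degree $d+2$, put
$$\omega_\xi=\kappa^*\beta[\xi]\in H^{d+3}(BG,\Z).$$
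We say that these classes {\em come from the cover} $\tG$.

Fix a Borel section $s:G\to\tG$ of $p$ with $s(1)=1$. For a closed subgroup $H\subset G$,
define a simplicial map $\iota:EH\to Y$ by
\begin{equation}\label{eiota}
\iota(x_0,\dots,x_n)=\big(f(s(x_i)),\ s(x_i)\,s(x_i^{-1}x_j)\,s(x_j)^{-1}\big).
\end{equation}

\begin{lem}\label{ltheta}
The cochain $\theta=\iota^*\xi$ is an invariant Borel cocycle representing
$\omega_\xi|_H$.
\end{lem}

\begin{proof}
Omitting $f$ in (\ref{eiota}) gives a lift $\tilde\iota:EH\to\widetilde Y$. We have
$\tilde\iota(gx)=\gamma\cdot\tilde\iota(x)$, where $\gamma_i=s(gx_i)s(x_i)^{-1}$. So $\theta$ is
invariant.

Let $F\subset H$ be finite. Then $\tilde\iota$ induces a map
$EF/F\to\widetilde Y/\T$, whose composite with (\ref{eequiv}) is the inclusion $BF\to BG$.
Thus $\theta|_F$ represents $\omega_\xi|_F$. The assertion now follows from Lemma \ref{ldetect}
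and the naturality of Wigner's isomorphism.
\end{proof}

\begin{lem}\label{llow}
Let $\Gs$ be a simply connected compact Lie group. Then $H^j(B\Gs,\Z)=0$ for
$j=1,2,3,5$. The group $H^4(B\Gs,\Z)$ is free, with a basis permuted by all automorphisms of
$\Gs$. The group $H^6(B\Gs,\Z)$ is torsion-free.
\end{lem}

\begin{proof}
The space $B\Gs$ is $3$-connected, and $H_4(B\Gs)=\pi_3\Gs$ is free with one generator
for each simple factor. The dual basis corresponds to the basic positive invariant forms
on the simple factors, and automorphisms permute these. Since $H_4$ is free, $H^5$
is torsion-free. It also vanishes rationally, so it is zero.

Let $T$ be a maximal torus, and consider the spectral sequence of $\Gs/T\to BT\to B\Gs$.
The differentials into bidegree $(6,0)$ come from the bidegrees $(4,1)$, $(3,2)$, $(2,3)$, $(1,4)$
and $(0,5)$. All these groups vanish, because $\Gs/T$ has no odd cohomology and
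$B\Gs$ is $3$-connected. So $H^6(B\Gs,\Z)$ embeds in $H^6(BT,\Z)$.
\end{proof}

\begin{thm}\label{ttorsion}
Assume one of the following:

(i) $d\le2$;\quad (ii) $d=3$ and $G$ is connected;\quad (iii) $G^0$ is a torus.

\noindent Then every class $\omega\in H^{d+3}(BG,\Z)$ of finite order comes from a finite
cover. If $G$ is connected, then $\tG$ can be taken connected, with every prime
divisor of $|A|$ dividing the order of $\omega$.
\end{thm}

\begin{proof}
Let $C$ be the identity component of the centre of $G^0$. Let $u\mapsto\bar u$ be the
universal covering $\Gs\to[G^0,G^0]$. Choose a finite subgroup $F_0\subset G$ meeting all components, with $F_0=1$
if $G$ is connected. It acts on $\Gs$ and $C$ by conjugation. For $n\ge1$ we have
the finite cover
$$\tG_n=(\Gs\times C)\rtimes F_0\longrightarrow G,\qquad (u,t,x)\mapsto\bar u\,t^nx.$$
The map $(u,t,x)\mapsto(u,t^m,x)$ is a morphism of covers $\tG_{nm}\to\tG_n$.

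Let $X_n$ belong to $\tG_n$. The integral Serre spectral sequence of Lemma \ref{lfib} has
\begin{equation}\label{eE2}
E_2^{i,j}(n)=\bigoplus_{k\ge0}H^i\big(X_n,\ H^{j-2k}(B\Gs)\otimes H^{2k}(BC)\big).
\end{equation}
On the $k$th summand, the map $E_2(n)\to E_2(nm)$ is the pull-back to $X_{nm}$ multiplied by $m^k$.

Put $r=d+3$. We claim that the summand with $k=0$ in $E_2^{i,r-i}(n)$ vanishes for
$0<i<r$. In case (iii) this holds because $\Gs=1$. In the other cases, Lemma \ref{llow}
leaves only $r-i=4$. If $r=5$, the summand is
$H^1(\pi_0G,H^4(B\Gs))$. It vanishes because the coefficients form a permutation
lattice for a finite group. If $r=6$, then $X_n$ is simply connected with finite
$\pi_2$, and the summand is ${\rm Hom}(\pi_2X_n,H^4(B\Gs))=0$. This proves the claim.

In all three cases $H^r(B\Gs\times BC)$ is torsion-free. So $\omega$ vanishes on the
fibre and has positive filtration. Suppose that it has filtration $i$ for the cover
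$\tG_n$, with $0<i<r$. Choose $m$ annihilating the finite group $E_2^{i,r-i}(n)$. By the
claim, this group maps to zero in $E_2(nm)$. So $\omega$ has filtration greater than
$i$ for $\tG_{nm}$. After finitely many steps $\omega$ has filtration $r$, which
means that it lies in the image of $\kappa^*$.

Finally, let $G$ be connected. Then the cover just found is connected, $A$ is
central, and $|X|=K(A,2)$. Write $A=A'\times A''$, where $A'$ is the sum of the primary components for the
primes dividing the order of $\omega$. We have
$$H^r(X,\Z)=H^r(K(A',2),\Z)\oplus H^r(K(A'',2),\Z).$$
The second summand has order prime to that of $\omega$ and to that of the first summand. So $\omega$ lies
in the image of the first summand. By naturality, it comes from the cover $\tG/A''$.
\end{proof}

\section{Realization on finite spin systems}

In this section we realize every class that comes from a finite cover, in any
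dimension, and we deduce our main theorem.

Fix a finite cover $\tG$ and a $\T$-invariant $(d+2)$-cocycle $\xi$ on $Y$. We first
find a finite-dimensional substitute for $L^2(\tG)$.

\begin{lem}\label{lW}
There are a finite-dimensional unitary representation $W$ of $\tG$, an orthogonal
decomposition $W=\bigoplus_{k\in K}W_k$ with $\gamma W_k=W_{f(\gamma)k}$, and a set $B$ of
homogeneous vectors with the following properties. The family
$(\lambda b)_{\lambda\in A,\,b\in B}$ is an orthonormal basis of $W$, and $B$ contains a vector
$b_*\in W_1$. If $\tG$ is connected, then $|B|$ can be taken to be a power of $|A|$.
\end{lem}

\begin{proof}
The group $A^0=A\cap\tG^0$ is central in $\tG^0$. By the Peter--Weyl theorem, for each
character $\chi$ of $A^0$ there is a nonzero finite-dimensional representation $V_\chi$ of $\tG^0$
on which $A^0$ acts by $\chi$. Taking multiples, we may assume that all the $V_\chi$ have
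the same dimension. Put $W_1=\bigoplus_\chi V_\chi$, and let $W$ be the representation of $\tG$ induced from $W_1$.

As a representation of $A^0$, each $W_k$ is a twist of $W_1$ by an automorphism of $A^0$. It is therefore a
multiple of the regular representation, and it has an orthonormal basis freely
permuted by $A^0$. Choose such a basis for one $k$ in each coset of $f(A)\backslash K$,
including $k=1$. Let $B$ be a set of representatives of the $A^0$-orbits in these bases.

Suppose that $\tG$ is connected, so that $|B|=\dim V_\chi$. Fix $\chi$ and a prime
$\ell\nmid|A|$. For a large $j$ with $\ell^j\equiv1\pmod{|A|}$, some multiple $V$ of $V_\chi$ has
dimension $\ell^ju$ with $\ell\nmid u$. Then $A$ acts on $\bigwedge^{\ell^j}V$ by $\chi$, and
this space has dimension $\binom{\ell^ju}{\ell^j}\equiv u\pmod\ell$. So the greatest
common divisor of the possible dimensions of $V_\chi$ divides a power of $|A|$.
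These dimensions form an additive semigroup, which thus contains all large powers of $|A|$.
\end{proof}

From now on we regard $\T$ as a discrete simplicial set. It is the disjoint union of the
contractible simplicial sets $E(p^{-1}(g))$ for $g\in G$. Choose a cochain $\mu$ on $Y$ with
$\delta\mu=\xi$. Since $\xi$ is invariant,
$$\Delta(\gamma,y)=\mu(\gamma\cdot y)-\mu(y)$$
is a $(d+1)$-cocycle on $\T\times Y$. The components of $\T\times Y$ are contractible, so
$\Delta=\delta\nu$ for some $d$-cochain $\nu$.

Let $\T(M)$ be the group of fields with values in $\T$. It consists of the families
$(\gamma_v)\in\tG^\Lambda$ for which $p(\gamma_v)$ is independent of $v$. It is an extension of $G$ by
$\N=A^\Lambda$, and it contains $\tG$ as the subgroup of constant families. For
$\gamma\in\T(M)$ and a field $\phi:M\to Y$, put
$$c(\gamma,\phi)=\sum_\sigma\epsilon(\sigma)\,\nu(\gamma|_\sigma,\phi|_\sigma).$$
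Then
\begin{equation}\label{estokes}
c(\gamma,\phi)=\langle\Delta,w\rangle\quad\mbox{ whenever }\partial w=(\gamma,\phi)_*[M].
\end{equation}

\begin{lem}\label{lc}
We have $c(\gamma'\gamma,\phi)=c(\gamma',\gamma\phi)+c(\gamma,\phi)$. If $\gamma$ is
constant with value in $\tG^0$, then $c(\gamma,\phi)=0$.
\end{lem}

\begin{proof}
The cycle $(\gamma',\gamma,\phi)_*[M]$ bounds a chain in $\T\times\T\times Y$. Evaluate the identity
$$\Delta(\gamma'\gamma,y)=\Delta(\gamma',\gamma\cdot y)+\Delta(\gamma,y)$$
on this chain and use (\ref{estokes}). For the second assertion, take $w$ in the contractible
simplicial subset $\{\gamma\}\times Y$. There $\Delta=0$, because the diagonal subgroup $\tG^0$ acts trivially on $Y$.
\end{proof}

Place $W$ on each vertex of $M$ and $\C[A]$ on each edge, and let $\Hc$ be the tensor product. Then
$\Hc=\bigoplus_\phi\Hc_\phi$, where
$$\Hc_\phi=\bigotimes_vW_{k_v}\otimes\bigotimes_{uv}\C|a_{uv}\rangle
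\quad\mbox{ for }\phi=(k_v,a_{uv}).$$
For $\gamma\in\T(M)$, let $R_0(\gamma)$ act by $\gamma_v$ at the vertex $v$ and by
$a\mapsto\gamma_ua\gamma_v^{-1}$ on the edge $uv$. It maps $\Hc_\phi$ to $\Hc_{\gamma\phi}$. Put
$$R(\gamma)=e(c(\gamma,\phi))\,R_0(\gamma)\quad\mbox{ on }\Hc_\phi.$$
By Lemma \ref{lc}, $R$ is a unitary representation of $\T(M)$.

For $\lambda\in A$ we have $c(\lambda_v,\phi)=c(\lambda_v,\phi)-c(1,\phi)$, and only the simplices containing $v$
contribute to this difference. So $R(\lambda_v)$ is supported within distance $1$ of $v$. Let $P_v$ be the
projection onto the span of $B$ in the copy of $W$ at $v$. It preserves the grading of $W$, so it
commutes with all the phases. Hence $P_v^\lambda$ is the projection onto the span of
$\lambda B$, and $(P_v)$ is a slice. The space $P\Hc$ belongs to the finite spin system with sites
\begin{equation}\label{esite}
\mathcal S=\C[B]\otimes\C[A]^{\otimes(2^d-1)}.
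\end{equation}

\begin{prop}\label{paction}
For $g\in G$, put $U(g)=JR(\tilde g)J^{-1}$, where $\tilde g\in\tG$ is any lift of $g$. Conjugation by
$U(g)$ defines an action $\alpha$ of $G$ on the spin system (\ref{esite}). For
$\tilde g\in\tG^0$ we have
\begin{equation}\label{egates}
U(g)=\prod_vu_v(\tilde g),
\end{equation}
where the $u_v$ are mutually commuting continuous representations of $\tG^0$, and $u_v$ is
supported within distance $1$ of $v$.
\end{prop}

\begin{proof}
The operator $R(\tilde g)$ normalizes $R(\N)$, so it preserves $\Hc^\N$. Two lifts of $g$ differ
by an element of $\N$. Thus $U$ is well defined and is a representation of $G$.

Each $R(\tilde g)$ is the product of an on-site unitary and one layer of phases, each phase being supported on a
simplex. By Lemma \ref{lslice}, $U(g)$ is a QCA of range bounded independently of $g$.

Let $\tilde g\in\tG^0$. Then $\tilde g$ centralizes $A$, and $c(\tilde g,\phi)=0$. So
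$R(\tilde g)=\prod_v\rho_v(\tilde g)$, where $\rho_v$ is the representation on the copy of $W$ at $v$.
Each $\rho_v(\tilde g)$ preserves the grading and commutes with $A$, so it is an invariant
operator. Put $u_v=J\rho_vJ^{-1}$. Then (\ref{egates}) holds, and the support of $u_v$ is given by Lemma \ref{lslice}(a).
Finally, (\ref{egates}) shows that $\alpha$ is continuous on $G^0$, hence on $G$.
\end{proof}

\begin{thm}\label{trealize}
The action $\alpha$ realizes $\omega_\xi$.
\end{thm}

\begin{proof}
Let $H\subset G$ be closed, and put $\widetilde H=p^{-1}(H)$. Adjoin $L^2(H)$ at each vertex. Let an element
$\gamma\in\T(M)$ lying over $g\in H$ act by $R(\gamma)\otimes\reg_g$. The projections $P_v\otimes1$ form a slice, and in
this slice $H$ acts by $U(g)\otimes\reg_g$. We shall compute the same action in a second slice.

For $x\in H$, the vectors $yb$ with $y\in p^{-1}(x)$ and $b\in B$ form an orthonormal basis of $W$.
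So we may identify $W\otimes L^2(H)=L^2(H,W)$ with $L^2(\widetilde H\times B)$, by sending $\Psi$ to the function
$$(y,b)\mapsto\langle yb,\Psi(p(y))\rangle.$$
Under this identification $\widetilde H$ acts by left translation of $y$, and the point $(y,b)$ has
degree $f(y)\deg b\in K$. The whole Hilbert space becomes the $L^2$-space of fields with values in
$Y'=Y(\widetilde H\times B)$. Let $q:Y'\to Y$ be the map induced by the degree. Then $\gamma$ acts by
\begin{equation}\label{emonomial}
|\phi\rangle\mapsto e(c(\gamma,q\phi))|\gamma\phi\rangle.
\end{equation}

Let $P'_v$ be multiplication by the indicator function of the condition $y_v\in s(H)$. The sets
$\lambda s(H)$ with $\lambda\in A$ partition $\widetilde H$, so $(P'_v)$ is a slice. Let $U'$ be the action of $H$ in this slice. By Lemma
\ref{lslice}, $U'$ is conjugate to $U\otimes\reg$ by a QCA.

The action $U'$ is on the $L^2$-space of fields with values in the simplicial subset $Z\subset Y'$
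where every $y_i$ has the form $s(x_i)$. For $g\in H$ and a simplex $z$ of $Z$, put
$$\gamma^g(z)_i=s(gx_i)s(x_i)^{-1},\qquad gz=\gamma^g(z)\cdot z\in Z.$$
On invariant vectors, all elements of $\T(M)$ lying over $g$ act in the same way. So (\ref{emonomial}) gives
$$U'(g)|z\rangle=e\big(c(\gamma^g(z),qz)\big)|gz\rangle.$$
The map $z\mapsto(\gamma^g(z),qz)$ from $Z$ to $\T\times Y$ is simplicial. It pulls $\Delta$ back to
$g^*\mu_Z-\mu_Z$, where $\mu_Z=q^*\mu$. By (\ref{estokes}),
\begin{equation}\label{ephase}
c(\gamma^g(z),qz)=\langle g^*\mu_Z-\mu_Z,w\rangle
\quad\mbox{ whenever }\partial w=z_*[M].
\end{equation}

Next we replace the edge variables $a_{ij}$ by
$$t_{ij}=s(x_i)^{-1}a_{ij}\,s(x_j)\,s(x_i^{-1}x_j)^{-1}\in A.$$
On fields this is a layer of edge permutations controlled by the variables $x_v$. The $t_{ij}$ are
unchanged by $H$. Thus the coordinates $(x_i;b_i,t_{ij})$ identify $Z$ with $EH\times Y(B)$, and $H$ acts on the
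first factor only. Let $\pi:Z\to EH$ be the projection. Let $j:EH\to Z$ be its section given by
$b_i=b_*$ and $t_{ij}=1$. Then $q\circ j$ is the map $\iota$ of (\ref{eiota}).

For a simplex of $Z$ with vertices $z_l=(x_l,b_l)$, put $\bar z_l=(x_l,b_*)$, and define the prism operator
$$D(z_0,\dots,z_n)=\sum_{l=0}^n(-1)^l(\bar z_0,\dots,\bar z_l,z_l,\dots,z_n).$$
Here an edge with a barred end has $t=1$, and the other edges keep their labels. The operator $D$
commutes with $H$ and satisfies $\partial D+D\partial=\id-j\pi$.

Given a field $z$, put $x=\pi z$, and choose a chain $w_0$ in $EH$ with $\partial w_0=x_*[M]$. We may take
$w=Dz_*[M]+jw_0$ in (\ref{ephase}). This gives
$$c(\gamma^g(z),qz)=\Phi_1(gz)-\Phi_1(z)+\langle g^*\iota^*\mu-\iota^*\mu,w_0\rangle,$$
where $\Phi_1(z)=\langle\mu_Z,Dz_*[M]\rangle$ is a local function. We have $\delta\iota^*\mu=\theta$, with
$\theta=\iota^*\xi$. By Lemma \ref{lstandard}, there is therefore a local function $\Phi$ with
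$$c(\gamma^g(z),qz)=s_\theta(g,x)+\Phi(gz)-\Phi(z).$$
In other words,
$$U'(g)=e(\Phi)\,(1\otimes S_\theta(g))\,e(-\Phi),$$
where $1$ acts on the variables $b$ and $t$. These variables form a copy of the spin system (\ref{esite}).
By Lemma \ref{ltheta}, $\theta$ represents $\omega_\xi|_H$.
\end{proof}

We can now prove our main theorem.

\begin{thm}\label{tmain}
Let $G$ be a compact Lie group, and let $\omega\in H^{d+3}(BG,\Z)$ have finite order. Assume that
$d\le2$, or that $d=3$ and $G$ is connected, or that $G^0$ is a torus. Then $\omega$ is realized by an
action of $G$ on a finite spin system by circuits of bounded depth.

If $G$ is connected and $n\ge 2$ is divisible by every prime dividing the order of $\omega$, then the
sites can be taken to be $(\C^n)^{\otimes k}$ for some $k$. In this case the action has the form (\ref{egates}).
\end{thm}

\begin{proof}
By Theorems \ref{ttorsion} and \ref{trealize}, $\omega$ is realized by an action $\alpha$ as above. Adjoining
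spins on which $G$ acts trivially does not affect this.

By (\ref{egates}), $\alpha_g$ is a single layer for $g\in G^0$. Let $F_0$ be a finite subgroup meeting all
components. For $g\in F_0$, the automorphism $\alpha_g\otimes\reg_g$ is conjugate to the circuit
$\id\otimes S_\theta(g)$, so it is a circuit. Hence $\alpha_g\otimes\id$ is a circuit on the system with sites
$\mathcal S\otimes\C[F_0]$. As $G=G^0F_0$, the action $\alpha\otimes\id$ consists of circuits of bounded depth.

If $G$ is connected, we take $F_0=1$. By the last assertions of Theorem \ref{ttorsion} and Lemma \ref{lW}, we can
arrange that $\dim\mathcal S$ divides a power of $n$. It remains to adjoin a trivially acted-on spin of the
complementary dimension.
\end{proof}

\begin{coro}\label{cclass}
Let $G$ be any compact Lie group. For $d=2$, every class in $H^5(BG,\Z)$ is realized on a finite
spin system. For $d=1$, a class in $H^4(BG,\Z)$ is realized on a finite spin system if and only
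if it has finite order.
\end{coro}

\begin{proof}
The rational cohomology of $BG$ vanishes in odd degrees, so $H^5(BG,\Z)$ is finite. Existence thus
follows in both cases from Theorem \ref{tmain}.

For the converse when $d=1$, note that an action in our sense is smooth, since each local operator lies in a
finite-dimensional invariant subspace. So it has an anomaly index in $H^4(BG,\Z)$ \cite{ks}. For finite groups this is the
index of \cite{en}, and up to an overall sign convention it has the properties listed in Remark \ref{rindex}. Liu proved that on a chain
with $n$-dimensional sites the index is annihilated by a power of $n$ (\cite{liu}, Theorem 1.1 and Section 4.2).
\end{proof}

\begin{example}\label{exso5}
Let $d=2$ and $G=SO(5)$. The group $H^5(BG,\Z)=\Z/2$ is generated by $W_5=\beta(\frac12w_4)$. This is
the anomaly of the $SO(5)$ symmetry of the deconfined quantum critical point \cite{wnmxs}.

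Take $\tG={\rm Spin}(5)$. Then a simplex of $Y$ is a $\Z/2$-valued $1$-cochain $a$, and $\kappa$ is the class $w_2$.
Put $\xi=\frac14\mathcal P(\delta a)$, where $\mathcal P$ is the Pontryagin square. Since
$\mathcal P(w_2)\equiv p_1+2w_4\pmod4$ \cite{tho}, we have $\omega_\xi=W_5$. For $W$ take the sum of the
$4$-dimensional spinor representation and four trivial representations. Then $|B|=4$ and
$\dim\mathcal S=4\cdot2^3$.

Thus $SO(5)$ acts exactly, with this anomaly, on five qubits per site. Averaging any self-adjoint local operator over
$SO(5)$ and summing its translates gives a finite-range Hamiltonian with this symmetry.
\end{example}

\begin{example}\label{exso3}
Let $G=SO(3)$, with $d$ arbitrary. We have $H^*(BG,\Z)=\Z[p_1,W_3]/(2W_3)$. Every torsion class is the
Bockstein of a polynomial in $w_2$ and $w_3=Sq^1w_2$, so it comes from the cover $SU(2)$. Take $W$ to be
the sum of the doublet and two singlets. By Theorem \ref{trealize}, every torsion anomaly of $SO(3)$ is realized on $2^d$ qubits per site. For $d=3$
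this gives the anomaly $\beta(\frac12w_2w_3)$ on eight qubits per site.
\end{example}

\begin{rem}\label{rlimits}
The restrictions on $d$ and $G$ in Theorem \ref{ttorsion} cannot simply be dropped. For
$G=\Z/2\times SU(2)$, every cover has $|X|\simeq B(\Z/2)$. So the product of $c_2$ with the generator of
$H^2(B(\Z/2),\Z)$ is a torsion class for $d=3$ that comes from no cover. For the exceptional group $G_2$, every $X$ is
contractible, while $H^7(BG_2,\Z)=\Z/2$. We do not know whether these two classes can be realized on
finite spin systems.
\end{rem}

\begin{thebibliography}{WNMXS}

\bibitem[AO]{ao} T. Ando and K. Ohmori, Symmetry spans and enforced gaplessness,
arXiv:2602.11696.

\bibitem[BBCW]{bbcw} M. Barkeshli, P. Bonderson, M. Cheng and Z. Wang, Symmetry
fractionalization, defects, and gauging of topological phases, {\em Phys. Rev. B}
{\bf 100} (2019), 115147.

\bibitem[BG]{bg} J. Becker and D. Gottlieb, The transfer map and fiber bundles,
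{\em Topology} {\bf 14} (1975), 1--12.

\bibitem[BCH]{bch} F. Benini, C. C\'ordova and P.-S. Hsin, On 2-group global symmetries
and their anomalies, {\em J. High Energy Phys.} {\bf 03} (2019), 118.

\bibitem[BP]{bp} L. Z. Brito and S. D. Pace, Lattice 2-group symmetries: operators,
defects, and gauging, arXiv:2609.10682.

\bibitem[CGLW]{cglw} X. Chen, Z.-C. Gu, Z.-X. Liu and X.-G. Wen, Symmetry protected
topological orders and the group cohomology of their symmetry group,
{\em Phys. Rev. B} {\bf 87} (2013), 155114.

\bibitem[Co]{cop} C. Copetti, Non-abelian lattice chiral symmetry from continuous anyon
chains, arXiv:2611.36666.

\bibitem[CGT]{cgt} A. M. Czajka, R. Geiko and R. Thorngren, Anomalies on the lattice,
homotopy of quantum cellular automata, and a spectrum of invertible states,
arXiv:2512.02105.

\bibitem[EN]{en} D. V. Else and C. Nayak, Classifying symmetry-protected topological
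phases through the anomalous action of the symmetry on the edge, {\em Phys. Rev. B}
{\bf 90} (2014), 235137.

\bibitem[FC]{fc} Y. Feng and Y.-A. Chen, Defining 2-group symmetries on lattices and
extracting their anomalies, arXiv:2610.37745.

\bibitem[GPVST]{gpvst} L. Gioia, S. D. Pace, R. Verresen, S.-H. Shao and R. Thorngren,
Disentangling the toric code, arXiv:2609.30363.

\bibitem[JY]{jy} M. Ji and B. Yang, $K$-theoretic obstructions to linearizing QCA
representations, arXiv:2606.19657.

\bibitem[KSo]{ks} A. Kapustin and N. Sopenko, Anomalous symmetries of quantum spin chains
and a generalization of the Lieb--Schultz--Mattis theorem, arXiv:2401.02533.

\bibitem[KT]{kt} A. Kapustin and R. Thorngren, Higher symmetry and gapped phases of gauge
theories, arXiv:1309.4721.

\bibitem[KX]{kx} A. Kapustin and S. Xu, Higher symmetries and anomalies in quantum lattice
systems, arXiv:2505.04719.

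\bibitem[KSh]{kaw} K. Kawagoe and W. Shirley, Anomaly diagnosis via symmetry restriction in
two-dimensional lattice systems, arXiv:2507.07430.

\bibitem[Lee]{lee} D. H. Lee, Supplements for the identity component in locally compact
groups, {\em Math. Z.} {\bf 104} (1968), 28--49.

\bibitem[Liu]{liu} R. Liu, Anomalies in quantum spin systems and Nielsen--Ninomiya type
theorems, arXiv:2602.13948.

\bibitem[NN]{nn} H. B. Nielsen and M. Ninomiya, A no-go theorem for regularizing chiral
fermions, {\em Phys. Lett. B} {\bf 105} (1981), 219--223.

\bibitem[SS]{ss} S. Seifnashri and W. Shirley, Disentangling anomaly-free symmetries of
quantum spin chains, arXiv:2503.09717.

\bibitem[TTVV]{ttvv} N. Tantivasadakarn, R. Thorngren, A. Vishwanath and R. Verresen, Pivot
Hamiltonians as generators of symmetry and entanglement, arXiv:2110.07599.

\bibitem[Th]{tho} E. Thomas, On the cohomology of the real Grassmann complexes and the
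characteristic classes of $n$-plane bundles, {\em Trans. Amer. Math. Soc.} {\bf 96} (1960), 67--89.

\bibitem[TPF]{tpf} R. Thorngren, J. Preskill and L. Fidkowski, Chiral lattice gauge theories
from symmetry disentanglers, arXiv:2601.04304.

\bibitem[TLE]{tle} Y.-T. Tu, D. M. Long and D. V. Else, Anomalies of global symmetries on the
lattice, arXiv:2507.21209.

\bibitem[WNMXS]{wnmxs} C. Wang, A. Nahum, M. A. Metlitski, C. Xu and T. Senthil, Deconfined
quantum critical points: symmetries and dualities, {\em Phys. Rev. X} {\bf 7} (2017), 031051.

\bibitem[WWW]{www} J. Wang, X.-G. Wen and E. Witten, Symmetric gapped interfaces of SPT and SET
states: systematic constructions, {\em Phys. Rev. X} {\bf 8} (2018), 031048.

\bibitem[Wi]{wig} D. Wigner, Algebraic cohomology of topological groups,
{\em Trans. Amer. Math. Soc.} {\bf 178} (1973), 83--93.

\end{thebibliography}

\end{document}
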